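\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bW}{{\mathbf W}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bw}{{\boldsymbol\omega}}
\newcommand{\brho}{{\boldsymbol\rho}}
\newcommand{\fm}{{\mathfrak m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{remark}[subsection]{Remark}

\begin{document}
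\title{Decomposition of direct images of Witt canonical sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $f:X\to Y$ be a surjective map of complex projective varieties with $X$ smooth. Koll\'ar \cite{k1,k2} proved three theorems about it: the sheaves $R^if_*\omega_X$ are torsion free, their twists by ample line bundles have no higher cohomology, and $\R f_*\omega_X$ is isomorphic to $\bigoplus R^if_*\omega_X[-i]$. Arapura \cite{arapura} found a short route to the decomposition, based on semistable reduction, hard Lefschetz for a logarithmic cohomology theory, and the trace. In characteristic $p$, vanishing already fails for the identity map \cite{raynaud}, and torsion freeness fails for birational maps \cite{hk}. Yet each of Arapura's ingredients has a counterpart there, if one gives up a power of $p$. This suggests replacing $\omega_X$ by the dualizing sheaf $W_m\omega_X$ of the scheme of Witt vectors of length $m$, and asking for a loss which is independent of $m$.

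We show that all three theorems hold in this form, in positive and also in mixed characteristic. Suppose that $f:X\to Y$ is a proper surjective map of integral schemes of finite type over a perfect field of characteristic $p$, or over a ring such as $\Z_p$, and that $X$ is regular. Theorem~\ref{thm:main} gives a single integer $N$, valid for every $m$, such that $p^N$ kills both the torsion of $R^if_*W_m\omega_X$ and the higher cohomology of its ample twists, and such that $\R f_*W_m\omega_X$ decomposes up to $p^N$. There is no restriction on $p$ or on the dimensions, and resolution of singularities is not assumed. For a fixed $m$, the statement is empty in characteristic $p$, and in mixed characteristic it amounts to Koll\'ar's theorems. The content is the uniformity.

Several special cases were known over perfect fields. Tanaka \cite{tanaka} proved Kodaira vanishing for Witt canonical sheaves. Baudin \cite{baudin}, answering a question studied by Chatzistamatiou and R\"ulling \cite{cr}, proved Grauert--Riemenschneider vanishing for the limit $W\omega_X$ up to isogeny. He obtained the stronger uniform vanishing in dimension at most three, and for projective varieties with isolated singularities. Baudin, Bernasconi and Posva \cite{bbp} proved uniform torsion freeness of $R^1f_*W_m\OO_X$ over a curve, allowing $X$ to have normal crossings. In mixed characteristic, the closest result is the vanishing theorem of Berthelot, Esnault and R\"ulling \cite{ber}, which follows from our torsion freeness over a discrete valuation ring (remark~\ref{rem:ber}). The descent from an alteration by means of a trace is used in all of \cite{ber,cr,bbp}.

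Here is the plan. The Witt vector cohomology of a semistable scheme can be recovered from its log prismatic cohomology by a presentation which has two terms, whatever $m$ may be. This is the source of the uniform bounds, and it settles torsion freeness over a base of dimension one. For a general base we map to a product of projective lines and remove one factor at a time, with the help of a generic cyclic cover. To decompose the direct image we split the Gysin map from a linear section, as Koll\'ar does. Hard Lefschetz gives a splitting at the generic point of $Y$, and we check that it has bounded denominators, one valuation at a time. The first section collects facts about Witt vectors, the second contains the prismatic comparison, and the third contains the main theorem and two applications.

Throughout, $\Lambda$ is either $\Z_{(p)}$ or a complete discrete valuation ring whose residue field $k$ has characteristic $p$ and satisfies $[k:k^p]<\infty$. Except for base changes to algebraically closed fields, all schemes are separated and essentially of finite type over such a ring. Varieties over $k$ are included by taking $\Lambda=k[[u]]$.

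\section{Some Witt geometry}

Our references for Witt vectors are \cite[appendix]{lz}, \cite{borger} and \cite[\S 2]{dm}. The $p$-typical Witt vectors of length $m$ on $X$ define a noetherian scheme $W_mX$, essentially of finite type over $W_m\Lambda$. The functor $W_m$ preserves open immersions and \'etale, finite and proper maps, and it commutes with \'etale base change. If $p=0$ on $X$, then $W_mX$ is a thickening of $X$. If $p$ is invertible, then the ghost maps $w_0,\ldots,w_{m-1}$ identify it with $m$ disjoint copies of $X$. We view a quasicoherent sheaf on $W_mX$ as a sheaf of $W_m\OO_X$-modules on $X$, by evaluating it on the open sets $W_mU$. This does not change its cohomology. Stalks and supports will be taken on $X$.

The images of the powers of the Verschiebung $V$ filter $W_m\OO_X$. The $r$th graded piece is $\OO_X$, which is a finite module via $w_r$. So $W_mX$ is Cohen--Macaulay when $X$ is. The filtration also shows that for a discrete valuation ring $R$ of residue characteristic $p$, the ring $W_m\hat R$ is the completion of $W_mR$, and that $W_m(X_{\hat R})=W_mX\otimes_{W_mR}W_m\hat R$.

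Fix a normalized dualizing complex on $W_m\Lambda$. Its exceptional inverse image is a dualizing complex on $W_mX$. For integral $X$, let $W_m\omega_X$ be its lowest nonzero cohomology sheaf. This has full support and satisfies $S_2$. Thus a section is the same as an element of the generic stalk which is regular at all points of codimension one.

Let $f:X\to Y$ be a proper surjective map of integral schemes, with $Y$ regular and with generic fibre of dimension $d$. If $Y=\Spec R$, the trace gives a pairing
\begin{equation}\label{eq:pair}
\langle\ ,\ \rangle: H^{d-j}(X,W_m\omega_X)\times H^j(X,W_m\OO_X)\to W_m\omega_R.
\end{equation}
By duality, this identifies the first group with the linear forms on the second in two cases: when $R$ is a field and $X$ is regular, and when $j=d$ and $f$ is flat. If $X$ is regular and $\dim Y=1$, duality gives an exact sequence
\begin{multline}\label{eq:dual}
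0\to \mathcal{E}xt^1(R^{i+1}f_*W_m\omega_X,W_m\omega_Y)\to R^{d-i}f_*W_m\OO_X\\
\to \mathcal{H}om(R^if_*W_m\omega_X,W_m\omega_Y)\to 0.
\end{multline}
Its first term is the Matlis dual of the torsion of $R^{i+1}f_*W_m\omega_X$. Here and below, the {\em torsion} of a sheaf on an integral scheme consists of the sections which vanish at the generic point.

A sequence $(\F_m)_{m\ge1}$ of $W_m\OO_Y$-modules is {\em negligible} if one power of $p$ kills all of its terms. {\em We regard sequences as objects of the quotient abelian category by the negligible ones.} A morphism in this category is $p^{-N}$ times a sequence of maps. Words such as zero, injective and torsion free, when applied to sequences, have this meaning. We write
$$\bW_X=(W_m\OO_X)_m,\qquad \bw_X=(W_m\omega_X)_m,\qquad \bH^j(X)=H^j(X,\bW_X).$$

We will need a standard fact about valuations. Let $X'\to X$ be a dominant map of integral schemes with $X'$ normal. By the dimension formula, the valuation of a codimension one point of $X'$ restricts to a trivial or divisorial valuation of the function field of $X$. In the second case, Zariski's lemma says that its ring is reached from $X$ by finitely many steps of blowing up the centre and localizing \cite[lemma 2.22]{ksing}.

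\begin{lemma}\label{lemma:pull}
Let $\pi:X'\to X$ be a dominant map of integral schemes of finite degree $e$, with $X$ regular and $X'$ normal. There are maps $\pi^*:W_m\omega_X\to\pi_*W_m\omega_{X'}$, compatible with composition. If $\pi$ is proper, then $tr\circ\pi^*=e$. In that case, for any $f:X\to Y$, the maps
$$R^if_*\bw_X\to R^i(f\pi)_*\bw_{X'},\qquad R^if_*\bW_X\to R^i(f\pi)_*\bW_{X'}$$
are split injective.
\end{lemma}

\begin{proof}
Let $K'/K$ be the extension of function fields, and $p^a$ its inseparable degree. Put $\tau=p^a\sum_\sigma W_m(\sigma)$, where $\sigma$ runs over the $K$-embeddings of $K'$ into $\bar K$. In characteristic $p$ we have $p^a=V^aF^a$, so the components of $p^ay$ are separable over $K$. Hence $\tau$ is a $W_mK$-linear map $W_mK'\to W_mK$. It is transitive in towers, and $\tau(1)=e$. Now
$$W_m\omega_{K'}=\Hom_{W_mK}(W_mK',W_m\omega_K),$$
and the trace is evaluation at $1$. Define $\pi^*x$ to be the map $y\mapsto\tau(y)x$.

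We must check that if $x$ is regular on $X$, then $\pi^*x$ is regular at each codimension one point $w$ of $X'$. Let $R=\OO_{X',w}\cap K$. If $b$ is the blow up of the closed point of a regular local scheme, then $\R b_*\OO=\OO$. Hence $\R b_*W_m\OO=W_m\OO$, and dually $b_*W_m\omega=W_m\omega$. By Zariski's lemma, $x\in W_m\omega_R$. Let $R'$ be the integral closure of $R$ in $K'$, which is finite over $R$. Then $\tau(W_mR')\subseteq W_mR$, so $\pi^*x$ lies in $\Hom(W_mR',W_m\omega_R)=W_m\omega_{R'}$. Since $\OO_{X',w}$ is a localization of $R'$, this proves regularity.

The identity $tr\circ\pi^*=e$ can be checked generically, and it gives the first splitting. Composing $\pi^*$ with the map from $W_m\omega_{X'}$ to the (shifted) dualizing complex, and then dualizing, gives the second.
\end{proof}

For a line bundle $L$ on $X$, let $[L]$ be the line bundle on $W_mX$ whose transition functions are the Teichm\"uller lifts of those of $L$. If $B$ is a field or a discrete valuation ring, let $B(c)$ be the localization of $B[c]$ at the prime generated by the maximal ideal of $B$.

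\begin{lemma}\label{lemma:line}
Let $X$ be regular and integral.
\begin{enumerate}
\item[(a)] Let $\LL=\Spec_X\bigoplus_{a\ge0}L^a$. Then $\bigoplus_{a\ge1}W_m\omega_X\otimes[L]^a$ is a direct summand of $W_m\omega_\LL$, as a module over $\bigoplus_{a\ge0}[L]^a$.
\item[(b)] Suppose that $X$ is a $B$-scheme, where $B$ has residue characteristic $p$. Then $H^i(X,W_m\omega)$ embeds into $H^i(X_{B(c)},W_m\omega)$, linearly over $W_m(H^0(X,\OO_X))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a ring $R$, the ring $W_m(R[c])$ is graded by $\Z[1/p]$, with $V^r[c^a]$ in degree $a/p^r$. It is finite over its part of integral degree, which is the polynomial ring $W_m(R)[c]$ on the Teichm\"uller lift of $c$ \cite[\S 2.1]{lz}. Therefore $W_m\LL$ is finite over the line bundle $\Spec\bigoplus[L]^a$ on $W_mX$, and the structure sheaf of the latter is a direct summand of $W_m\OO_\LL$. Dualizing gives (a).

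Only one prime of $W_m(B[c])$ lies above the prime of $W_m(B)[c]$ generated by the maximal ideal of $W_mB$, and its local ring is $W_m(B(c))$. So on localizing (a) for the trivial bundle, we find a summand of $H^i(X_{B(c)},W_m\omega)$ which is a faithfully flat base change of $H^i(X,W_m\omega)$.
\end{proof}

An {\em alteration} is a proper surjective generically finite map of integral schemes. We use two forms of de Jong's theorem.
\begin{enumerate}
\item[(A1)] Let $X\to S$ be a proper surjective map of integral schemes, with $S$ excellent of dimension at most one. There are alterations $X'\to X$ and $S'\to S$ with regular sources, and a compatible projective map $X'\to S'$ with smooth generic fibre \cite[thm 3.5]{it}, \cite[thm 1.2.9]{temkin}.
\item[(A2)] Let $X$ be integral, proper and flat over a complete discrete valuation ring $R$. It has an alteration which is projective and strictly semistable over a finite extension of $R$, with geometrically connected generic fibre \cite[thm 6.5]{dj}.
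\end{enumerate}

\section{Some prismatic cohomology}

We work over rings $R$ of two types, each presented as $A/\xi$.
\begin{enumerate}
\item[(I)] $R$ is a complete discrete valuation ring with residue field $k$ as before. Let $A_0$ be a Cohen ring of $k$ with a Frobenius lift $\phi$. Put $A=A_0[[u]]$ and $\phi(u)=u^p$, and send $u$ to a uniformizer. Then $\xi$ is an Eisenstein polynomial if $R$ has characteristic zero, and $\xi=p$ otherwise.
\item[(II)] $R$ is a noetherian domain of characteristic $p$ with a finite $p$-basis. Let $A$ be a flat $p$-complete lift with a Frobenius lift $\phi$ \cite[\S 1]{bm}, and let $\xi=p$.
\end{enumerate}
The function field of an integral scheme of characteristic $p$, and the ring of any small enough affine open set, are of type II. In both types $(A,\xi)$ is a bounded prism \cite{bs}, the ring $A$ is a regular domain, and $\phi$ is finite and flat.

In type I, we call a proper $R$-scheme {\em semistable} if it is \'etale locally smooth over $R[x_1,\ldots,x_n]/(x_1\cdots x_n-c)$ with $c\ne0$. This condition is stable under finite extensions of $R$, and it implies normality. We use the log structure of functions which are invertible on the generic fibre, and on $A$ the pre-log structure generated by $u$. A semistable scheme is then log smooth and saturated over $R$, so it is of Cartier type modulo $p$. In type II, semistable will mean smooth and proper, with trivial log structures.

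Let $X$ be semistable, and let $\Delta$ be its log prismatic complex relative to $A$. This is a complex of \'etale sheaves on the $p$-adic completion of $X$, with a semilinear endomorphism $\phi$. Put $\bar\Delta=\Delta/\xi$, the quotient being derived, and let $\Omega^\bullet$ be the log de Rham complex. Koshikawa and Yao prove the following \cite{kosh}, \cite[thm 2 and \S 5]{ky}.
\begin{enumerate}
\item[(P1)] $\mathcal H^0(\bar\Delta)=\OO_X$ and $\mathcal H^a(\bar\Delta)\cong\Omega^a$.
\item[(P2)] Frobenius identifies $\phi^*\Delta$ with $L\eta_\xi\Delta$. Modulo $\xi$, this gives a multiplicative isomorphism $\phi^*\Delta/\xi\cong\Omega^\bullet$.
\item[(P3)] $\R\Gamma(\Delta)$ commutes with base change. Over a perfect field it is crystalline cohomology, up to a Frobenius twist of the scalars.
\end{enumerate}
The subcomplex $\eta_\xi$ is divisible by $\xi$ in positive degrees. So by (P2), the reduction of $\phi^*\Delta\to\Delta$ modulo $\xi$ is the composite
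\begin{equation}\label{eq:frob}
\Omega^\bullet\to\OO_X\to\bar\Delta.
\end{equation}

Let $\cC$ be the category of finitely generated $A[1/p]$-modules $M$ equipped with an isomorphism $(\phi^*M)[1/\xi]\cong M[1/\xi]$. By (P1), the $A$-module $H^j(\Delta)$ is finitely generated. By (P2), $M^j(X)=H^j(\Delta)[1/p]$ belongs to $\cC$. The next lemma is well known.

\begin{lemma}\label{lemma:proj}
Every object of $\cC$ is projective. Hence $\cC$ is an abelian tensor category with internal Homs, and base change from $A[1/p]$ to any field is exact and faithful on $\cC$.
\end{lemma}

\begin{proof}
A Fitting ideal $J$ of an object agrees with $\phi(J)A[1/p]$ after inverting $\xi$. We show that if $J$ is nonzero, it is the unit ideal.

If $\xi=p$, put $J_0=J\cap A$. By flatness, $\phi(J_0)A=J_0$. The image of $J_0$ in the noetherian domain $R$ is then a nonzero ideal equal to its own Frobenius power. So it is $R$, and $J_0=A$.

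Otherwise $J$ is generated by a distinguished polynomial $P$, and $\phi(P)=\xi^aP$ with $a\ge0$. Comparing orders at $u=0$ gives $P(0)\neq0$. If $P$ had roots, with least absolute value $\delta<1$, then all roots of $\phi(P)$ would have absolute value at least $\delta^{1/p}>\delta$. This is impossible because $P$ divides $\phi(P)$.
\end{proof}

Let $\K$ be an algebraically closed field. For a smooth proper $\K$-scheme, we write $H^j$ for de Rham cohomology in characteristic zero, and for $M^j$ in characteristic $p$. Call a linear map between such groups {\em admissible} if it preserves the Hodge subspace $F^1$ in the first case, or commutes with $\phi$ in the second.

Suppose that $R\subseteq\K$. We define a specialization $M\mapsto M_\K$ on $\cC$. It is base change along $A\xrightarrow{\phi}A\to\K$ in characteristic zero, and along the canonical map $A\to W(R)\to W(\K)[1/p]$ in characteristic $p$. By (P2) and (P3), $M^j(X)_\K=H^j(X_\K)$, compatibly with pullbacks and cup products.

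\begin{thm}\label{thm:comp}
\mbox{}
\begin{enumerate}
\item[(a)] For smooth proper $\K$-schemes, an admissible map $\alpha:H^j(Z)\to H^j(X)$ induces a morphism $\bH(\alpha):\bH^j(Z)\to\bH^j(X)$. This construction respects sums, composites and pullback maps.
\item[(b)] If $X$ is semistable over $R$, then $\bH^j(X)\to\bH^j(X_\K)$ is injective.
\item[(c)] Let $Z$ and $X$ be semistable over $R$, and let $\alpha:M^j(Z)\to M^j(X)$ be a morphism in $\cC$. Then $\alpha_\K$ is admissible, and $\bH(\alpha_\K)$ carries $\bH^j(Z)$ into $\bH^j(X)$.
\end{enumerate}
\end{thm}

Part (b) is of course also true for smooth proper schemes over a field of characteristic zero. The presentation used in the proof is modelled on Zink's formula for the Cartier module of a display \cite{zink}; see \cite{andr} for related constructions. Over a perfect field, it reflects the theorem of Bloch and Illusie that Witt vector cohomology is the part of crystalline cohomology of slope less than one \cite{illusie}.

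\begin{proof}
Let $D$ be an object of the log prismatic site of $X$. Its $\delta$-structure gives a homomorphism $\lambda:D\to W(D/\xi)$ with $F\lambda=\lambda\phi$. Since $\delta(\xi)$ is a unit, $\lambda(\xi)=V(\epsilon)$ for a unit $\epsilon\in W(R)$. Define $\theta_0=\lambda$ and $\theta_{r+1}(x)=V(\epsilon\,\theta_r(x))$. The identity $V(\epsilon)\lambda(x)=V(\epsilon\lambda(\phi x))$ shows that $\theta_r(\xi x)=\theta_{r+1}(\phi x)$. We obtain a complex
\begin{equation}\label{eq:pres}
0\to D^m\xrightarrow{\ \partial\ }D^m\xrightarrow{\ \theta\ }W_m(D/\xi)\to0,
\end{equation}
where $(\partial x)_r=\xi x_r-\phi(x_{r-1})$ for $0\le r<m$, with $x_{-1}=0$, and $\theta(x)=\sum\theta_r(x_r)$. It is $A$-linear if $A$ acts on the $r$th factor through $\phi^r$. Filter it by the index $r$ and by the powers of $V$. Up to a unit, each graded piece is $0\to D\xrightarrow{\xi}D\to D/\xi\to0$. So \eqref{eq:pres} is exact.

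Let $\cW_m$ be the derived direct image of the sheaf $D\mapsto W_m(D/\xi)$ on the \'etale site. It is the cone of $\partial$ on $\Delta^m$, and $\mathcal H^0(\cW_m)=W_m\OO_X$ by (P1). By the filtration and formal GAGA, passing to the \'etale site of the $p$-adic completion has not changed $H^j(W_m\OO_X)$.

For a finitely generated $A$-module $M$ with a semilinear endomorphism, let $\Psi(M)$ be the sequence of cokernels of $\partial$ on $M^m$. This is an additive functor, so it depends only on $(M[1/p],\phi)$. By lemma~\ref{lemma:proj}, $\xi$ is injective on $M^{j+1}(X)$. Since $\partial$ is triangular, its kernel on $H^{j+1}(\Delta)^m$ lies in the $p$-power torsion, whose exponent is independent of $m$. Therefore
$$\Psi(M^j(X))\cong (H^j(\cW_m))_m .$$
We may compute the left side from the double dual $M$ of $H^j(\Delta)$. The $R$-module $M/\xi$ is torsion free because $M$ is reflexive, and $\Psi(M)_m$ is an iterated extension of $m$ copies of $M/\xi$.

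Next let $Q=\tau_{\ge1}\bar\Delta$, and let $\kappa:\Delta\to Q$ be the projection. The map $\kappa\xi$ has a canonical null homotopy, and by \eqref{eq:frob} we can choose one for $\kappa\phi$. Together they define a map $\gamma:\cW_m\to Q^m$ with $\gamma\theta=\kappa^{\oplus m}$. It respects the filtrations by $r$, and it is the projection $\bar\Delta\to Q$ on graded pieces. So its fibre is an iterated extension of copies of $\OO_X$. This fibre lies in degree zero, and must be $\mathcal H^0(\cW_m)$. We get an exact sequence
\begin{equation}\label{eq:long}
H^{j-1}(\cW_m)\xrightarrow{\gamma}H^{j-1}(Q)^m\to H^j(W_m\OO_X)\to H^j(\cW_m)\xrightarrow{\gamma}H^j(Q)^m,
\end{equation}
in which the groups $H^*(Q)$ are finitely generated $R$-modules.

Suppose that $R$ has characteristic $p$. Then $p$ kills $H^*(Q)$, so the natural map $\bH^j(X)\to\Psi(M^j(X))$ is an isomorphism. Taking $R=\K$ gives (a), and compatibility with base change gives (c). The map $A\to W(\K)$ factors through the discrete valuation ring $A_{(p)}$, so $M\otimes W(\K)$ is free. On graded pieces, $\Psi(M)\to\Psi(M\otimes W(\K))$ is the injection $M/p\to (M/p)\otimes_R\K$. This proves (b).

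Now suppose that the characteristic is zero. Over $\K$ we have $H^j(W_m\OO)=(H^j/F^1)^m$ in ghost coordinates, and we define $\bH(\alpha)$ diagonally. This gives (a).

Write $M^j=M^j(X)$. By lemma~\ref{lemma:proj}, $H^j(\bar\Delta)[1/p]=M^j/\xi$, and $\phi^*M^j/\xi$ is the de Rham cohomology of the generic fibre. These have the same dimension. So the degeneration of the Hodge to de Rham spectral sequence forces the spectral sequence arising from (P1) to degenerate after inverting $p$. In particular, the cokernel of $H^{j-1}(\Delta)\to H^{j-1}(Q)$ is killed by a power of $p$. Since $\gamma\theta=\kappa^{\oplus m}$, the same power kills the cokernel of the first map in \eqref{eq:long}. Hence
\begin{equation}\label{eq:short}
0\to\bH^j(X)\to\Psi(M^j)\to (H^j(Q)^m)_m
\end{equation}
is exact. The modules $\Psi(M)_m$ have no $p$-torsion, and this proves (b).

By \eqref{eq:frob} and the two degenerations, the map $\phi^*M^j/\xi\to M^j/\xi$ has kernel $F^1$ and image $H^j(\OO_X)[1/p]$. Thus for $\alpha$ as in (c), the map $\alpha_\K$ is admissible, and the map that it induces on $H^j(\OO)$ is the restriction of $\bar\alpha=\alpha\bmod\xi$. The ghost maps identify $H^j(\cW_m)[1/p]$ with $(M^j/\xi)^m$. Now $w_s\theta_r$ is zero for $s<r$, and is a fixed element of $R$ times $\phi^{s-r}\bmod\xi$ for $s\ge r$. So $\Psi(\alpha)$ becomes $\bar\alpha^{\oplus m}$ under this identification. It follows that the composite
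$$\bH^j(Z)\to\Psi(M^j(Z))\xrightarrow{\Psi(\alpha)}\Psi(M^j(X))\to(H^j(Q)^m)_m$$
lands in the $p$-power torsion, which is negligible. By \eqref{eq:short}, $\Psi(\alpha)$ carries $\bH^j(Z)$ into $\bH^j(X)$, and it agrees there with $\bH(\alpha_\K)$.
\end{proof}

\begin{cor}\label{cor:curve}
Let $Y$ be a regular integral curve over a field, or the spectrum of a discrete valuation ring of residue characteristic $p$. Let $f:X\to Y$ be proper and surjective, with $X$ regular and integral. Then $R^jf_*\bW_X$ and $R^if_*\bw_X$ are torsion free.
\end{cor}

\begin{proof}
The two assertions are equivalent by \eqref{eq:dual}. For a curve in characteristic zero they follow from \cite{k1}, after reducing to the projective case by lemma~\ref{lemma:pull}. If $Y$ is local, we may complete it. Then $X$ stays regular by excellence, and we apply (A2), lemma~\ref{lemma:pull} and theorem~\ref{thm:comp}(b) to its components. Finally let $Y$ be a curve in characteristic $p$. Over a dense open set, (A1) gives an alteration which is smooth and proper over a ring of type II, and the same argument applies. The local case takes care of the finitely many remaining points.
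\end{proof}

\begin{remark}\label{rem:ber}
Let $X$ be regular, proper and flat over a mixed characteristic $\Lambda$, and suppose that $H^j(\OO)$ vanishes on the generic fibre. Then $\bH^j(X)=0$ by the corollary. The divided ghost maps $w_r/p^r$ identify the kernel of $W_m\OO_X\to W_m(\OO_X/p)$ with $(p\OO_X)^m$, whose cohomology has torsion of bounded exponent. So $\bH^j(X/p)=0$ as well. This recovers the vanishing theorem of \cite{ber}, from which its authors deduce congruences for the number of rational points.
\end{remark}

\section{Main theorems}

\begin{thm}\label{thm:main}
Let $f:X\to Y$ be a proper surjective map of integral schemes of finite type over $\Lambda$, with $X$ regular.
\begin{enumerate}
\item[(a)] There is an $N$ such that $p^N$ kills the torsion of $R^if_*W_m\omega_X$ for all $i$ and $m$.
\item[(b)] There is an $N$ such that for every $m$ there is a morphism
$$\bigoplus_i R^if_*W_m\omega_X[-i]\to\R f_*W_m\omega_X$$
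in the derived category of $W_mY$ which induces multiplication by $p^N$ on each cohomology sheaf.
\item[(c)] Suppose that $Y$ is projective over an affine scheme of finite type over $\Lambda$, and that $L$ is an ample line bundle on $Y$. There is an $N$ such that
$$p^NH^j(Y,R^if_*W_m\omega_X\otimes[L]^a)=0$$
for all $i$ and $m$, all $j>0$ and all $a>0$.
\end{enumerate}
\end{thm}

By (a), $p^N$ kills $R^if_*W_m\omega_X$ whenever $i$ exceeds the dimension of the generic fibre. For generically finite $f$, this is Grauert--Riemenschneider vanishing.

We begin with a lemma which replaces Serre vanishing in the proof of (a). Fix a prime $\ell\ne p$, and let $B$ be a field or a discrete valuation ring containing the group $G$ of $\ell$th roots of unity. Put $B''=B(c_1)(c_2)$. Let $t$ be the coordinate on $\PP^1$, and let $C\to\PP^1_{B''}$ be the $G$-cover
$$z^\ell=\frac{t-c_1}{t-c_2}.$$
Given a regular scheme $X$ over $\PP^1_B$, let $X_C$ be its base change to $C$. The divisors $t=c_1$ and $t=c_2$ on $X_{B''}$ are disjoint, and they are regular because they are localizations of $X\times\mathbb A^1$. So $X_C$ is regular. It is integral if $X$ is integral and these divisors are nonempty.

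\begin{lemma}\label{lemma:cover}
Suppose that $B=K$ is a field, that $X$ is regular and integral, and that $X\to\PP^1_K$ is proper and surjective. Let $g:X_C\to C$ be the projection. Then $G$ acts trivially on $H^1(C,R^ig_*\bw_{X_C})$.
\end{lemma}

\begin{proof}
Let $d$ be the relative dimension, and $j=d-i$. By \eqref{eq:dual}, corollary~\ref{cor:curve} and Serre duality, our group is dual to $H^0(C,R^jg_*\bW)$. This is a quotient of $\bH^j(X_C)$ by the Leray spectral sequence. By torsion freeness it embeds into $\bH^j(X_\eta)$, where $X_\eta$ is the generic fibre of $g$. So we must show, for $\zeta\in G$, that the composite
\begin{equation}\label{eq:zeta}
\bH^j(X_C)\xrightarrow{\zeta-1}\bH^j(X_C)\to\bH^j(X_\eta)
\end{equation}
is zero.

Apply (A1) over $\bar K$ and descend to a finite extension $K_1$. We get an alteration $X'\to X$ and a generically smooth map $X'\to C'$. Here $X'$ and $C'$ are smooth and projective over $K_1$, and $C'$ is a geometrically connected curve, finite over $\PP^1$. Let $\K$ be an algebraically closed field containing $K_1$ and the function field of $C$. Let $C''$ be the normalization of $(C'\times_{\PP^1}C)$ over $\K$, and let $X''=X'\times_{C'}C''$.

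The $c_i$ are transcendental over $K_1$. So at each point of $C'_\K$ above $c_1$ or $c_2$, the fibre of $X'$ is smooth, and the ramification index over $\PP^1$ is the inseparable degree of $C'\to\PP^1$, which is prime to $\ell$. Thus $C''\to C'_\K$ is a connected $G$-cover, totally ramified at these points and \'etale elsewhere. It follows that $X''$ is smooth, and that $G$ acts trivially on one of the smooth fibres of $X''\to C''$.

For $y\in H^j(X'')$, the class $(\zeta-1)y$ restricts to zero on that fibre. Its restrictions to the smooth fibres form a flat section for the Gauss--Manin connection (a section of a convergent isocrystal in characteristic $p$). So they all vanish. Take the fibre $X''_\tau$ over a point $\tau\in C''(\K)$ which lifts the generic point of $C$. By theorem~\ref{thm:comp}(a), the composite \eqref{eq:zeta} becomes zero in $\bH^j(X''_\tau)$.

It remains to see that $\bH^j(X_\eta)\to\bH^j(X''_\tau)$ is injective. The function field $K(t)(c_2,z)$ of $C$ is purely transcendental over $K(t)$. Adjoining $c_2$ and $z$ to the generic fibre of $X'\to C'$ therefore gives an alteration of $X_\eta$. This is smooth over its ground field, and its base change to $\K$ is $X''_\tau$. Now use lemma~\ref{lemma:pull} and theorem~\ref{thm:comp}(b).
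\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}(a)]
We may assume that $Y$ is affine, and embed it into $(\PP^1_\Lambda)^n$. After compactifying $X$ and applying (A1) and lemma~\ref{lemma:pull}, it suffices to prove the following statement.
\begin{quote}
Let $B$ be a field or a discrete valuation ring, of residue characteristic $p$. Let $X$ be regular and integral, and let $f:X\to(\PP^1_B)^n$ be proper. Then $\F^i=R^if_*\bw_X$ is torsion free on $Y=f(X)$.
\end{quote}
We use induction on $n$, for all $B$ at once. The case $n=0$ is either trivial or is corollary~\ref{cor:curve}. For $n>0$, we may assume after an \'etale base change that $B$ contains $G$. Write $(\PP^1_B)^n=\PP^1\times S$, with projection $q$ to $S$, and let $Y_1=q(Y)$. Let $\T\subseteq\F^i$ be the torsion.

Localizing at the generic point of the closed fibre of $\PP^1_B$ gives a proper map to $S_{B(t)}$, to which the induction hypothesis applies. So after replacing $\T$ by $p^N\T$ for a fixed $N$, the projection of the support $\Sigma_m$ of $\T_m$ to $\PP^1_B$ misses that point. This projection is closed, so it is finite over $B$. In particular, $\Sigma_m$ is finite over $S$. We will use the Leray sequence
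\begin{equation}\label{eq:leray}
0\to R^1q_*\F^{i-1}\to R^i(qf)_*\bw_X\to q_*\F^i\to0.
\end{equation}
Its middle term is torsion free on $Y_1$ by induction.

Suppose first that $Y\to Y_1$ is generically finite. Then the left term of \eqref{eq:leray} is torsion, so it is zero. Therefore $q_*\F^i$ is torsion free. But $q_*\T$ is torsion, so $q_*\T=0$. Since $\Sigma_m$ is finite over $S$, we get $\T=0$.

Otherwise $Y=\PP^1\times Y_1$. Let $K$ be the function field of $Y_1$. By corollary~\ref{cor:curve} for $X_K\to\PP^1_K$, we can multiply $\T$ by a further power of $p$ and assume that $q(\Sigma_m)\ne Y_1$ for all $m$. Denote base change to $B''$ by a double prime. Let $\G^i$ be the complement of the $G$-invariants in the $i$th direct image of $\bw_{X_C}$ on $Y''$. Taking the corresponding summand of \eqref{eq:leray} for $X_C$, we find an extension of $q_*\G^i$ by $R^1q_*\G^{i-1}$ which is torsion free on $Y_1''$, by induction over $B''$. The generic stalk of $R^1q_*\G^{i-1}$ vanishes by lemma~\ref{lemma:cover}. So this term is zero, and $q_*\G^i$ is torsion free.

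Let $\T''_m\subseteq R^if''_*W_m\omega_{X''}$ be the subsheaf of sections supported on $\Sigma''_m$. The set $\Sigma_m''$ misses the branch locus $t=c_1,c_2$, because the $c_i$ are transcendental over the residue field of $B$. Off the branch locus, \'etale base change gives
$$\G^i_m=R^if''_*W_m\omega_{X''}\otimes\mathcal E_m,$$
with $\mathcal E_m$ locally free of rank $\ell-1$. Thus $\T''\otimes\mathcal E$ is contained in $\G^i$. Its supports are finite over $Y_1''$ and do not dominate it. As before, it must vanish. So $\T''=0$, and then $\T=0$ by lemma~\ref{lemma:line}(b).
\end{proof}

We turn to the decomposition. Let $K$ be the function field of $Y$, and let $d=\dim X_K$. Fix $0\le i\le d$ and put $j=d-i$. Choose a finite extension $K'/K$, a smooth projective geometrically connected $K'$-variety $X'$, and an alteration $\pi:X'\to X_K$. After enlarging $K'$, choose a smooth geometrically connected subvariety $\iota:Z\to X'$ of dimension $j$. We take it to be an intersection of $i$ hyperplane sections if $j>0$, and a rational point if $j=0$. Let $\K\supset K'$ be algebraically closed, and large enough that every completion of $K'$ at a discrete valuation embeds in it over $K'$.

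The pairing $\iota^*y\cup\iota^*y'$ on $H^j(X'_\K)$, with values in $H^{2j}(Z_\K)$, is nondegenerate by hard Lefschetz. In characteristic $p$ this comes from \cite{weil2,km} and specialization. So we can define an orthogonal projection $\rho:H^j(Z_\K)\to H^j(X'_\K)$ by
$$\iota^*\rho(z)\cup\iota^*y=z\cup\iota^*y\quad\text{for all }y.$$
It satisfies $\rho\iota^*=1$. The next lemma bounds its denominators.

\begin{lemma}\label{lemma:int}
The map $\rho$ is admissible, and $\bH(\rho)$ restricts to a left inverse $\brho:\bH^j(Z)\to\bH^j(X')$ of $\iota^*$.

Let $R$ be a regular domain with fraction field $K'$. Let $\cZ$ be a proper flat model of $Z$ over $R$. Let $\X$ be regular, integral and projective over $R$, with an alteration $a:\X_{K'}\to X'$. Assume either that
\begin{enumerate}
\item[(i)] $R$ is of type II, $\cZ\subseteq\X$ are smooth models of $Z\subseteq X'$, and $a=1$; or that
\item[(ii)] $R$ is a discrete valuation ring.
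\end{enumerate}
Then $a^*\brho$ carries the image of $\bH^j(\cZ)$ into the image of $\bH^j(\X)$.
\end{lemma}

\begin{proof}
We first make an observation about rings of type I or II. Let $\cZ_0\to\X_0$ be a map of semistable schemes, where the geometric generic fibre of $\cZ_0$ is connected of dimension $j$. Let $E\subseteq M^j(\X_0)$ be a subobject such that restriction and cup product give a nondegenerate pairing on $E_\K$. By lemma~\ref{lemma:proj}, the composite
$$E\to M^j(\cZ_0)\to\Hom(E,M^{2j}(\cZ_0))$$
is an isomorphism in $\cC$. So the orthogonal projection onto $E_\K$ is the specialization of a morphism $M^j(\cZ_0)\to M^j(\X_0)$, and theorem~\ref{thm:comp}(c) applies to it.

Taking $E$ to be the whole module proves case (i), and over the field $K'$ it proves the first assertion in characteristic $p$. In characteristic zero, $\rho$ is the Gysin map followed by the inverse of the Lefschetz isomorphism, up to a scalar. So it is defined over $K'$ and respects the Hodge filtration.

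Consider case (ii). If the residue characteristic is zero, then we may take $m=1$, work over $\mathbb C$, and replace $\cZ$ by a regular projective model which dominates it. By \cite[thm 2.6]{k2}, the modules $H^j(\cZ,\OO)$ and $H^j(\X,\OO)$ are the pieces $Gr^0_F$ of the canonical extensions of the corresponding variations of Hodge structure. Since $a^*\rho$ is a morphism of variations, it preserves them.

So assume that the residue characteristic is $p$. The scheme $\hat\X=\X\otimes\hat R$ is regular. By repeated use of (A2), we can find a finite extension $R_1$ of $\hat R$, with fraction field $K_1\subset\K$, and the following semistable $R_1$-schemes. Their generic fibres are written in ordinary type.
\begin{enumerate}
\item $\X_0$ is a disjoint union of alterations of the components of $\hat\X$. Let $a_0:X_0\to X'_{K_1}$ be the resulting map.
\item $\X_1$ has two maps $p_1,p_2$ to $\X_0$, which give a surjection of $X_1$ onto the fibre product of $a_0$ with itself.
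\item $\cZ_0$ has maps to $\cZ$ and to $\X_0$ which are generically compatible over $X'$. The first gives an alteration $b:Z_0\to Z_{K_1}$, and $Z_0$ is geometrically connected.
\end{enumerate}
For the last one, choose a $j$-dimensional subvariety of $a_0^{-1}(Z)$ which dominates $Z$, and alter its closure in $\cZ\times\X_0$.

Let $E$ be the kernel of $p_1^*-p_2^*:M^j(\X_0)\to M^j(\X_1)$. We claim that $E_\K=a_0^*H^j(X'_\K)$. One inclusion is clear. For the other, note that $a_0^*a_{0*}$ is given by a cycle supported on the fibre product. This lifts to a cycle $\beta$ on $X_1$ with rational coefficients. If $p_1^*y=p_2^*y$, then
$$a_0^*a_{0*}y=p_{2*}(\beta\cup p_1^*y)=p_{2*}\beta\cup y.$$
The case $y=1$ shows that $p_{2*}\beta=\deg a_0$, and the claim follows.

Since $b^*$ is an isomorphism on $H^{2j}$, the pairing on $E_\K$ is nondegenerate, and the projection $\rho_0$ onto $E_\K$ satisfies $\rho_0b^*=a_0^*\rho$. By the observation, $\bH(\rho_0)$ carries $\bH^j(\cZ_0)$ into $\bH^j(\X_0)$. By theorem~\ref{thm:comp}(b) over $K_1$, it follows that $a_0^*\brho$ carries $\bH^j(\cZ)$ into the image of $\bH^j(\X_0)$ in $\bH^j(X_0)$. The retraction $\bH^j(\X_0)\to\bH^j(\hat\X)$ of lemma~\ref{lemma:pull} is linear, so it passes to generic fibres. Applying it shows that $a^*\brho$ carries $\bH^j(\cZ)$ into the image of $\bH^j(\hat\X)$. We conclude by the faithful flatness of $W_mR\to W_m\hat R$.
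\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}(b)]
Let $\F^i=R^if_*\bw_X$. It is enough to treat one $i$ at a time. For $i>d$ the zero map works, by (a). For $i\le d$ we use the preceding notation. By \eqref{eq:pair}, we can transpose $\brho$ and define
$$\sigma:H^i(X_K,\bw)\xrightarrow{\ \pi^*\ }H^i(X',\bw)\xrightarrow{\ \brho^\vee\ }H^0(Z,\bw).$$
The trace for $\iota$ is the transpose of $\iota^*$. So $\sigma$ followed by the trace for $\pi\iota$ is multiplication by $\deg\pi$.

Let $\bar Z$ be a normal integral scheme, proper over $X$, whose generic fibre over $Y$ is $Z$. Write $g:\bar Z\to Y$. We claim that $\sigma$ extends to a morphism $\F^i\to g_*\bw_{\bar Z}$. Let $w$ be a codimension one point of $\bar Z$ outside the generic fibre, and let $x$ be a germ of $\F^i_m$ at $g(w)$. We must show that $p^N\sigma(x)$ is regular at $w$, for an $N$ independent of $w$, $m$ and $x$.

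Suppose we have data $R,\cZ,\X,a$ as in lemma~\ref{lemma:int}, such that $\Spec R$ maps to $Y$, the map $\pi a$ extends to $\X\to X$, and $\OO_{\bar Z,w}$ is a local ring of $\cZ$. Localize $R$ at the image of $w$. By lemma~\ref{lemma:pull}, $(\pi a)^*x$ lies in $H^i(\X,W_m\omega)$. For $z\in H^j(\cZ,W_m\OO)$, the projection formula gives
$$\deg a\cdot\langle\sigma(x),z\rangle=\deg a\cdot\langle\pi^*x,\brho z\rangle=\langle(\pi a)^*x,a^*\brho z\rangle .$$
By lemma~\ref{lemma:int}, a fixed power of $p$ times the right side lies in $W_m\omega_R$. By \eqref{eq:pair} for $\cZ$, it follows that $p^N\sigma(x)$ is regular at $w$, with $N$ depending only on the data.

Such data exist for every $w$. Take the divisorial valuation ring $R=\OO_{\bar Z,w}\cap K'$, let $\cZ$ be the normalized closure of $Z$ in $\bar Z\times_Y\Spec R$, and obtain $\X$ from (A1). If $w$ has residue characteristic zero, no power of $p$ is needed. If $K$ has characteristic zero, only finitely many other $w$ remain. If $K$ has characteristic $p$, then spreading out over a dense open subset of $Y$ gives one set of data of the form (i), which serves for all but finitely many $w$. This proves the claim.

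The trace for $\bar Z\to X$ gives maps $g_*W_m\omega_{\bar Z}[-i]\to\R f_*W_m\omega_X$. Composing them with a fixed multiple of $\sigma$, we get maps
$$\F^i_m[-i]\to\R f_*W_m\omega_X.$$
The induced endomorphism of $\F_m^i$ is generically multiplication by a nonzero integer $e$, independent of $m$. It therefore differs from $e$ by a map into the torsion. By (a), a further fixed power of $p$ kills the difference. Finally, the prime to $p$ part of $e$ is a unit.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}(c)]
Let $\LL=\Spec_Y\bigoplus_{a\ge0}L^a$. The map from $\LL$ to the cone $\Spec\bigoplus H^0(Y,L^a)$ is proper and birational. Let $\tilde f:\tilde X\to\LL$ be the base change of $f$. By (b), $H^j(\LL,R^i\tilde f_*\bw)$ is a summand of $H^{i+j}(\tilde X,\bw)$, which is torsion free over the cone by (a). For $j>0$ this summand is also torsion, so it vanishes. By lemma~\ref{lemma:line}(a), it contains $\bigoplus_{a>0}H^j(Y,R^if_*\bw_X\otimes[L]^a)$.
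\end{proof}

The same device yields the analogue of Koll\'ar's injectivity theorem.

\begin{cor}
Let $X$ be regular, integral and proper over an affine scheme of finite type over $\Lambda$, and let $L$ be a semiample line bundle on $X$. There is an $N$ such that $p^N$ kills the kernel of
$$[s]:H^i(X,W_m\omega_X\otimes[L]^a)\to H^i(X,W_m\omega_X\otimes[L]^{a+b})$$
for all $i$ and $m$, all $a>0$ and $b\ge0$, and all nonzero $s\in H^0(X,L^b)$.
\end{cor}

\begin{proof}
The map $\Spec_X\bigoplus L^a\to\Spec\bigoplus H^0(X,L^a)$ is proper and surjective, and $s$ is a nonzero function on its target. Apply theorem~\ref{thm:main}(a) and lemma~\ref{lemma:line}(a).
\end{proof}

Recall that a domain is a {\em splinter} if it is a direct summand of each of its finite extensions. Our last result says that a mixed characteristic splinter which has a resolution is Witt rational. It is a counterpart of the results on $F$-rational singularities in \cite{baudin}.

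\begin{cor}
In theorem~\ref{thm:main}, suppose that $f$ is birational, and that $R=\OO_{Y,y}$ is a splinter of mixed characteristic. There is an $N$ such that $p^N$ kills $(R^jf_*W_m\OO_X)_y$ for all $j>0$ and all $m$.
\end{cor}

\begin{proof}
Localize at $y$. Let $\fm$ be the maximal ideal and $n=\dim R$. Let $R^+$ and $X^+$ be the absolute integral closures. Bhatt \cite{bhatt} proved that $H^i_\fm(R^+)=0$ for $i<n$, and that $R^+/p\cong\R\Gamma(X^+,\OO/p)$. Since $R$ is a splinter, it is Cohen--Macaulay, and $H^n_\fm(R)\to H^n_\fm(R^+)$ is injective.

By induction along the Verschiebung filtration, $H^n_\fm(W_mR)$ injects into
$$H^n_\fm(W_mR^+)=H^n_\fm(\R\Gamma(X^+,W_m\OO)).$$
So it injects into $H^n_\fm(\R f_*W_m\OO_X)$. By local duality, the inclusion $f_*W_m\omega_X\subseteq W_m\omega_R$ is an equality. By theorem~\ref{thm:main}(a), the cone of $\R f_*W_m\omega_X\to W_m\omega_R$ is now killed by a power of $p$ which is independent of $m$. Dualizing, the same holds for the cone of $W_mR\to\R f_*W_m\OO_X$.
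\end{proof}

\end{document}
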